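\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\sr}{sr}
\DeclareMathOperator{\rr}{rr}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Stable rank and real rank of uniform Roe algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

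\begin{abstract}
We determine the stable rank of the uniform Roe algebra of every bounded geometry metric space. It is one, two or infinite, and it is finite exactly when the space satisfies a uniform form of amenability. We also show that the real rank is always zero or one. For a space of finite asymptotic dimension, it is zero exactly when the first uniformly finite homology group of every subspace injects into that of the whole space.

Li and Willett conjectured that real rank zero cannot occur in asymptotic dimension two or more. We disprove this with a two-dimensional space built from M\"obius bands, and we prove it in every finite dimension from four on.
\end{abstract}

\maketitle

\section{Introduction}

A uniform Roe algebra encodes the large-scale geometry of a discrete metric space, and one would like to read off its noncommutative dimensions from that geometry. Li and Willett \cite{LW} did this at the bottom of the scale. This paper treats the remaining values of two such dimensions: Rieffel's stable rank $\sr$ \cite{Rie}, and the real rank $\rr$ of Brown and Pedersen \cite{BP}.

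We first fix the setting.

\begin{defi}
A \emph{space} is a metric space $X$ of bounded geometry: for each $r$, the closed balls $B(x,r)$ have uniformly bounded cardinality. We write $N_r(Y)$ for the closed $r$-neighbourhood of a subset $Y$. An operator $a$ on $\ell^2(X)$ has \emph{propagation at most $r$} if $a_{xy}=0$ whenever $d(x,y)>r$. The bounded operators of finite propagation form a $*$-algebra $\C_u[X]$, whose norm closure is the \emph{uniform Roe algebra} $C^*_u(X)$.
\end{defi}

\begin{defi}
The \emph{asymptotic dimension} $\asdim X$ is the least $d$ such that for every $r$, the space $X$ is covered by $d+1$ families (`colours') of uniformly bounded sets, with distinct sets of the same colour more than $r$ apart.
\end{defi}

The main theorem of Li and Willett \cite[Theorem 2.2]{LW} shows that $\asdim X=0$ is equivalent to each of several properties of $C^*_u(X)$, among them nuclear dimension zero and stable rank one. For nuclear dimension the rest of the scale is now known: Guo, Li, Zhang and Zhu \cite{GLZZ} proved that it is at most one whenever it is finite. For stable rank, Li and Willett found the value $2$ for $\Z^n$ and the value $\infty$ for non-amenable spaces. They suggested that no further values occur, and asked for a geometric description \cite[Remark 2.5]{LW}. The relevant notion turns out to be the following one, due to Ma and Wu \cite{MW}.

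\begin{defi}
A space $X$ is \emph{ubiquitously amenable} if for all $r,\epsilon>0$ there is $S$ such that every ball of radius $S$ contains a non-empty set $F$ with $|N_r(F)|\leq(1+\epsilon)|F|$.
\end{defi}

Our first theorem is proved in Section \ref{sr sec}.

\begin{thm}\label{sr thm}
For every non-empty space $X$,
\[
\sr C^*_u(X)=\begin{cases}1&\text{if }\asdim X=0,\\ 2&\text{if $\asdim X>0$ and $X$ is ubiquitously amenable},\\ \infty&\text{if $X$ is not ubiquitously amenable}.\end{cases}
\]
\end{thm}

\begin{cor}
Let $G$ be a countable group. The stable rank of $\ell^\infty(G)\rtimes_r G$ is $1$ if $G$ is locally finite, $2$ if $G$ is amenable but not locally finite, and $\infty$ otherwise.
\end{cor}

We turn next to real rank. Li and Willett showed that $C^*_u(\Z^2)$ does not have real rank zero, and bounded the real rank of $C^*_u(\Z^n)$ by three. They conjectured that real rank zero fails whenever $\asdim X\geq2$ \cite[Theorem 3.1 and Conjecture 3.9]{LW}. An and Liu \cite{AL} recently proved that real rank zero holds when $\asdim X\leq1$, so the conjecture would have given a complete answer. We show that the answer is homological instead. Write $H_*(X)$ for the uniformly finite homology of Block and Weinberger \cite{BW}, with integer coefficients.

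\begin{thm}\label{rr thm}
Let $X$ be a space.
\begin{enumerate}
\item The real rank of $C^*_u(X)$ is at most one.
\item If $X$ has property A, then $\rr C^*_u(X)=0$ if and only if $K_1(C^*_u(Y))\to K_1(C^*_u(X))$ is injective for every $Y\subseteq X$.
\item If $\asdim X<\infty$, then $\rr C^*_u(X)=0$ if and only if $H_1(Y)\to H_1(X)$ is injective for every $Y\subseteq X$.
\end{enumerate}
\end{thm}

The three parts are proved in Sections \ref{diag sec}, \ref{k sec} and \ref{hom sec}. The condition in (3) says that if a bounded flow is the boundary of a bounded $2$-chain, then it also bounds one within its own support. This fails for a line in $\Z^2$. Part (2) is analogous to the criterion of Pasnicu and R\o rdam \cite{PR} for purely infinite algebras.

In Sections \ref{ex sec} and \ref{high sec} we apply (3) to the conjecture.

\begin{thm}\label{conj thm}
\begin{enumerate}
\item There is a space $X$ with $\asdim X=2$ and $\rr C^*_u(X)=0$.
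\item If $4\leq\asdim X<\infty$, then $\rr C^*_u(X)=1$.
\end{enumerate}
\end{thm}

Thus the conjecture is false, and for spaces of finite asymptotic dimension it can fail only in dimensions two and three. We do not know whether it fails in dimension three. In infinite dimension we have only the criterion in Theorem \ref{rr thm}(2), and without property A we do not decide between the values zero and one.

The analytic arguments combine two tools. The first is a deterministic version of Wegner's estimate \cite{Weg} for random Schr\"odinger operators, obtained by maximizing a determinant. The second is the solution of the Kadison--Singer problem by Marcus, Spielman and Srivastava \cite{MSS}, in the form given by Kyng, Luh and Song \cite{KLS}. These tools need neither amenability nor property A. For related comparison results in the case of amenable groups, see \cite{ELNZ}.

\section{Diagonal perturbations}\label{diag sec}

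In this section we show that a small diagonal perturbation spreads out the approximate null vectors of a self-adjoint operator, and that such spread-out vectors can be compressed into a sparse subset. The first consequence is Theorem \ref{rr thm}(1).

We need some conventions. A subset $Q$ of a space $Z$ is \emph{coarsely dense} if $Z=N_r(Q)$ for some $r$. There is then a map $\pi:Z\to Q$ that moves points a bounded distance, and any such map is at most $m$-to-one for some $m$. We write $nY$ for $Y\times\{1,\dots,n\}$. Disjoint unions of subsets of $X$ are regarded as subspaces of some $nX$, so their uniform Roe algebras are corners in $M_n(C^*_u(X))$.

We write $(a;b)$ for the column operator $\xi\mapsto(a\xi,b\xi)$. It is bounded below if and only if $a^*a+b^*b$ is invertible. For an operator $v$ defined on $\ell^2(X)$, put $\|v\|_c=\sup_x\|v\delta_x\|$. If $P$ is a projection, then $\|P\|_c$ is the supremum of $\|\xi\|_\infty$ over unit vectors $\xi$ in its range. We will repeatedly use the following consequence of the inequality $\|(1-P)\xi\|\leq\|a\xi\|/\eta$, where $P=\chi_{[0,\eta]}(|a|)$:
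\begin{equation}\label{below}
\text{if $w$ is bounded below on the range of $\chi_{[0,\eta]}(|a|)$, then $(a;w)$ is bounded below.}
\end{equation}

\begin{lem}\label{wegner}
Let $h$ be a bounded self-adjoint operator on $\ell^2(X)$, and let $\epsilon,\eta>0$. There is $V:X\to\{\pm\epsilon\}$ such that every unit vector $\xi$ with $\|(h+V)\xi\|\leq\eta$ satisfies $\|\xi\|_\infty^2\leq2\eta/\epsilon$. In particular, $\|\chi_{[-\eta,\eta]}(h+V)\|_c^2\leq2\eta/\epsilon$.
\end{lem}

\begin{proof}
It is enough to arrange that $G=(h+V+i\eta)^{-1}$ has $|G_{xx}|\leq1/\epsilon$ for all $x$. For then $\|G^*\delta_x\|^2=|\mathrm{Im}\,G_{xx}|/\eta\leq1/(\epsilon\eta)$, and
\[
|\xi(x)|^2=|\langle(h+V+i\eta)\xi,G^*\delta_x\rangle|^2\leq2\eta^2/(\epsilon\eta).
\]
If $X$ is finite, choose $V$ to maximize $|\det(h+V+i\eta)|$. Changing the sign of $V(x)$ multiplies the determinant by $1-2V(x)G_{xx}$. This factor has modulus at most one, so $|G_{xx}|\leq1/\epsilon$.

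In general, apply this to the compressions of $h$ to an exhausting sequence of finite sets, and pass to a subsequence along which the functions $V$ converge pointwise. The perturbed compressions converge strongly to $h+V$, hence so do their resolvents.
\end{proof}

The theorem of Kyng, Luh and Song \cite{KLS} implies that for any finitely many vectors $u_i$ in a Hilbert space, there are signs $s_i$ with
\[
\Big\|\sum_is_iu_iu_i^*\Big\|\leq4\Big\|\sum_i\|u_i\|^2u_iu_i^*\Big\|^{1/2}.
\]

\begin{lem}\label{signs}
Suppose $v,v':\ell^2(X)\to H$ satisfy $\|v\|,\|v'\|\leq L$ and $\|v\|_c,\|v'\|_c\leq\delta$. Then there is $s:X\to\{\pm1\}$ with $\|vsv'^*\|\leq8L\delta$.
\end{lem}

\begin{proof}
Put $u=(v;v')$, and apply the quoted theorem to the vectors $u\delta_x$ with $x$ in a finite set $F$. This gives signs with $\|us1_Fu^*\|\leq4(2\delta^2\cdot2L^2)^{1/2}=8L\delta$. Exhausting $X$ and taking a pointwise limit of the signs gives $\|usu^*\|\leq8L\delta$. The operator $vsv'^*$ is a matrix entry of $usu^*$.
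\end{proof}

\begin{lem}\label{compress}
Let $\pi:Z\to Q$ be at most $m$-to-one, and let $v:\ell^2(Z)\to H$ be a contraction. There is an operator $w:\ell^2(Z)\to\ell^2(Q)$ of the form $w\delta_x=\pm\delta_{\pi(x)}$ such that
\[
\|v(w^*w-1)v^*\|\leq16m^3\|v\|_c.
\]
In particular, if $v$ is a projection with $\|v\|_c\leq1/(32m^3)$, then $w$ is bounded below on its range.
\end{lem}

\begin{proof}
Partition $Z$ into sets $Z_1,\dots,Z_m$ on which $\pi$ is injective, and let $p_j$ be the partial isometry induced by $\pi|_{Z_j}$. We choose signs $s_j$ on $Z_j$ recursively. Put $W_j=\sum_{i<j}p_is_i$. The operator $vW_j^*p_j$ has norm at most $m$, and $\|vW_j^*p_j\|_c\leq m\|v\|_c$. So Lemma \ref{signs} gives $s_j$ with $\|vs_jp_j^*W_jv^*\|\leq8m^2\|v\|_c$. For $w=\sum_jp_js_j$ we have
\[
w^*w-1=\sum_j(s_jp_j^*W_j+W_j^*p_js_j),
\]
and the estimate follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rr thm}(1)]
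Let $h_1,h_2\in\C_u[X]$ be self-adjoint contractions and let $\epsilon>0$. We must find self-adjoint perturbations of size at most $\epsilon$ whose squares have invertible sum.

Choose $M\geq1$ with $\sum_y|(h_2)_{yx}|\leq M$ for all $x$. For $\eta>0$, take $V$ from Lemma \ref{wegner} for $h_1$, and put $P=\chi_{[-\eta,\eta]}(h_1+V)$. Both $\|P\|_c$ and $\|Ph_2\|_c$ are at most $\delta=M\sqrt{2\eta/\epsilon}$. Lemma \ref{signs} gives signs $s$ with $\|Psh_2P\|\leq8\delta$. For $\xi$ in the range of $P$,
\[
\|(h_2+\epsilon s)\xi\|^2\geq\epsilon^2\|\xi\|^2+2\epsilon\,\mathrm{Re}\langle sh_2\xi,\xi\rangle\geq(\epsilon^2-16\epsilon\delta)\|\xi\|^2.
\]
If $\eta$ is small, then \eqref{below} shows that $(h_1+V)^2+(h_2+\epsilon s)^2$ is invertible.
\end{proof}

\section{Stable rank}\label{sr sec}

In this section we prove Theorem \ref{sr thm}. Recall that $\sr C^*_u(X)\leq2$ means that the columns $(a_1;a_2)$ which are bounded below are dense in $C^*_u(X)^2$. The main point is that any operator can be made bounded below by a small perturbation and an arbitrarily sparse set of extra rows.

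We write $\vol$ for the square root of the Gram determinant of a finite family of vectors, with value $1$ on the empty family. Adjoining a vector multiplies the volume by the distance from that vector to the span of the others.

\begin{lem}\label{rows}
Let $a\in\C_u[X]$, let $Q\subseteq X$ be coarsely dense, and let $\epsilon>0$. There are $V:X\to\{\pm\epsilon\}$ and $w\in1_Q\C_u[X]$ such that $(a+V;w)$ is bounded below.
\end{lem}

The proof makes an extremal choice and then applies Hall's marriage theorem. A similar pattern, for a different extremal problem, appears in \cite[Section 2]{GLZZ}.

\begin{proof}
Rescale so that $\|a\|+\epsilon<1$, and let $a$ have propagation at most $r$. Fix an at most $m$-to-one map $\pi:X\to Q$ moving points a bounded distance, and put $\tau=\epsilon^{4m}$. We claim that there are $V:X\to\{\pm\epsilon\}$ and $J\subseteq X$ such that
\begin{align}
\|(a+V)\xi\|&\geq\tau\|\xi\|_\infty&&\text{for all }\xi\in\ell^2(J),\label{flat}\\
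|F\setminus J|&\leq|N_{2r}(F)\setminus F|+|F|/(4m)&&\text{for all finite }F\subseteq X.\label{small}
\end{align}

Let $X_0\subseteq X$ be finite. Choose $V$ and $J\subseteq X_0$ to maximize
\[
\tau^{-|J|}\vol\big((a+V)\delta_x:x\in J\big).
\]
Deleting a point of $J$ cannot increase this quantity. So each of these columns is at distance at least $\tau$ from the span of the others, which is \eqref{flat}.

Now let $F\subseteq X_0$, and put $J'=(J\setminus N_{2r}(F))\cup F$. Modify $V$ on $F$ to a function $V'$ with $|\det 1_F(a+V')1_F|\geq\epsilon^{|F|}$. This is possible because the average of $\det(1_F(a+V')1_F)\prod_{x\in F}\mathrm{sign}\,V'(x)$ over all choices is $\epsilon^{|F|}$. The columns indexed by $F$ are orthogonal to those indexed by $J\setminus N_{2r}(F)$, and all columns have norm at most one. Hence the volume for $(V',J')$ is at least $\epsilon^{|F|}$ times the volume for $(V,J)$. Maximality gives $|J'|-|J|\leq|F|/(4m)$. Since $|J'|-|J|\geq|F\setminus J|-|N_{2r}(F)\setminus F|$, this gives \eqref{small} for $F\subseteq X_0$. A pointwise limit as $X_0$ exhausts $X$ proves the claim.

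Put $S=X\setminus J$. For finite $E\subseteq S$, let $F_0=E$ and $F_{i+1}=N_{2r}(F_i)$. Summing \eqref{small} over $F_0,\dots,F_{4m-1}$ gives $4m|E|\leq2|F_{4m}|$, so $|\pi(F_{4m})|\geq2|E|$. By Hall's theorem there are injections $t_1,t_2:S\to Q$ with disjoint images that move points a bounded distance. The set $Q'=Q\setminus t_1(S)$ contains $t_2(S)$, so it is still coarsely dense in $X$.

Let $b$ be the restriction of $a+V$ to $\ell^2(J)$. By \eqref{flat}, $\|\chi_{[0,\eta]}(|b|)\|_c\leq\eta/\tau$ for every $\eta>0$. Taking $\eta$ small, Lemma \ref{compress} and \eqref{below} give a finite propagation operator $w:\ell^2(J)\to\ell^2(Q')$ with $(b;w)$ bounded below. Extend $w$ by setting $w\delta_x=\delta_{t_1(x)}$ for $x\in S$. Then $\|w\xi\|^2=\|1_S\xi\|^2+\|w1_J\xi\|^2$, and it follows that $(a+V;w)$ is bounded below.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sr thm}]
By \cite[Theorem 2.2]{LW}, the stable rank is one if and only if $\asdim X=0$.

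Suppose that $X$ is ubiquitously amenable, and let $T=(a_1;a_2)$ have propagation at most $r$. There is a family of disjoint, uniformly bounded sets $F_i$ with coarsely dense union such that $|N_r(F_i)|<2|F_i|$. Counting dimensions, we find unit vectors $\xi_i\in\ell^2(F_i)^2$ with $T^*\xi_i=0$. Choose $y_i\in F_i$, and a unitary $u\in M_2(\C_u[X])$ that preserves each $\ell^2(F_i)^2$ and takes $\xi_i$ to $(0,\delta_{y_i})$. Then $Q=\{y_i\}$ is coarsely dense, and $uT=(b_1;b_2)$ satisfies $1_Qb_2=0$.

Apply Lemma \ref{rows} to $b_1$, and rescale $w$ so that $\|w\|\leq\epsilon$. As $b_2$ and $w$ have orthogonal ranges, $u^*(b_1+V;b_2+w)$ is bounded below. It lies within $2\epsilon$ of $T$, so $\sr C^*_u(X)\leq2$.

Suppose now that $X$ is not ubiquitously amenable. There are $r,\epsilon>0$ and points $x_n$ such that $|N_r(F)|>(1+\epsilon)|F|$ for all non-empty $F\subseteq B(x_n,n)$. Iterating, we find $s$ such that $|N_s(F)|\geq2|F|$ for all $F\subseteq B(x_n,n-s)$.

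The iterated $r$-neighbourhoods of $x_n$ grow strictly until they leave $B(x_n,n)$. So some point has distance between $n/2-r$ and $n/2$ from $x_n$. Fixing a base point $o$, we can therefore choose $y_n\in B(x_n,n/2)$ with $d(o,y_n)\geq n/4-r$. Put $Z_n=B(y_n,n/8)$, and pass to a subsequence along which $Z_n\subseteq B(x_n,n-s)$ and the sets $N_s(Z_n)$ are disjoint. Let $Z=\bigcup Z_n$. Hall's theorem gives $v_1,v_2\in\C_u[X]$ with $v_i^*v_i=1_Z$ and $v_1^*v_2=0$.

The set
\[
I=\{a\in C^*_u(X):\|a1_{B(y_n,t)}\|\to0\text{ for every }t\}
\]
is a proper closed ideal containing $1-1_Z$. Thus $C^*_u(X)/I$ contains two isometries with orthogonal ranges, and so has infinite stable rank \cite[Proposition 6.5]{Rie}. Stable rank does not increase under quotients \cite[Theorem 4.3]{Rie}, so $\sr C^*_u(X)=\infty$.
\end{proof}

\section{Real rank zero and $K$-theory}\label{k sec}

In this section we prove Theorem \ref{rr thm}(2). Put $A=C^*_u(X)$. For $Y\subseteq X$, let $I_Y$ be the closed ideal generated by $1_Y$. It is the closure of $\bigcup_s1_{N_s(Y)}A1_{N_s(Y)}$, and it contains $C^*_u(Y)$ as a full corner. So the condition in the theorem says that $K_1(I_Y)\to K_1(A)$ is injective, or equivalently that $K_0(A)\to K_0(A/I_Y)$ is surjective.

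\begin{defi}
A self-adjoint element $h\in C^*_u(X)$ can be \emph{bordered by} $Z$ if there is an invertible self-adjoint element of $C^*_u(X\sqcup Z)$ of the form $\left(\begin{smallmatrix}h&\beta\\\beta^*&g\end{smallmatrix}\right)$.
\end{defi}

Multiplying on both sides by $1\oplus t$ for small $t>0$ shows that $h\oplus0$ is then a limit of invertible self-adjoint elements. Our plan is to split off a zero summand from a given operator, and to use it as a border for the rest. The $K$-theoretic hypothesis supplies some border, and the work lies in making it small enough.

If $g$ is invertible, then the matrix above is invertible if and only if the Schur complement $h-\beta g^{-1}\beta^*$ is. We refer to this as \emph{eliminating} $g$. For example, if $h'$ is invertible and $h\oplus h'$ can be bordered by $Z$, then eliminating $h'$ shows that $h$ can be bordered by $Z$.

\begin{lem}\label{select}
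Let $T$ be a bounded operator on $\ell^2(Z)$, let $\nu,\tau>0$, and put $\widehat T=(T;\nu1)$. There is $J\subseteq Z$ such that
\begin{enumerate}
\item $\|\widehat T\xi\|\geq\tau\|\xi\|_\infty$ for all $\xi\in\ell^2(J)$;
\item for each $x\in Z$ there is $\xi\in\ell^2(J)$ with $\|\widehat T(\delta_x-\xi)\|\leq\tau$.
\end{enumerate}
\end{lem}

\begin{proof}
Among subsets $J$ of a finite set $Z_0$, maximize $\tau^{-|J|}\vol(\widehat T\delta_x:x\in J)$. Deleting a point gives (1), and adding a point gives (2) for $x\in Z_0$. Now take a pointwise limit as $Z_0$ exhausts $Z$. The vectors in (2) have norm at most $1+\tau/\nu$, so they have weak limit points.
\end{proof}

\begin{lem}\label{five}
Let $Q$ be coarsely dense in a space $Z$. The self-adjoint elements of $C^*_u(Z)$ that can be bordered by $5Q$ are dense in the set of all self-adjoint elements.
\end{lem}

\begin{proof}
Fix an at most $m$-to-one map $Z\to Q$ moving points a bounded distance, and put $\tau=1/(224m^3)$. By Lemma \ref{wegner}, it suffices to border a self-adjoint $g$ with $\|\chi_{[-\eta,\eta]}(g)\|_c\leq\tau$ for some $\eta>0$. Let $f:\R\to[0,1]$ be continuous, equal to $0$ on $(-\infty,\eta/2]$ and to $1$ on $[\eta,\infty)$. Put $T_\pm=f(\pm g)$, so that $\|1-T_+-T_-\|_c\leq\tau$.

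Let $T$ be either of $T_\pm$, and apply Lemma \ref{select} with a small $\nu\leq\tau$. Write $T_J$ for the restriction of $T$ to $\ell^2(J)$. Part (1) gives $\|\chi_{[0,\nu]}(|T_J|)\|_c\leq\sqrt2\nu/\tau$. So if $\nu$ is small enough, Lemma \ref{compress} and \eqref{below} give a finite propagation operator $w:\ell^2(J)\to\ell^2(Q)$ such that $u=(T_J;w)$ is bounded below. Rescale $w$ so that $\|w\|\leq\nu$. The range projection $u(u^*u)^{-1}u^*$ belongs to $C^*_u(Z\sqcup Q)$. For $\xi$ as in part (2) we have $\|w\xi\|\leq\nu\|\xi\|\leq2\tau$, so $(T\delta_x,0)$ is within $3\tau$ of the range of $u$.

Use separate copies of $Q$ for the two signs. We obtain projections $E_\pm\in C^*_u(Z\sqcup Q\sqcup Q)$. They lie under the spectral projections of $\tilde g=g\oplus1\oplus(-1)$ for $[c,\infty)$ and $(-\infty,-c]$ respectively, where $c=\min\{1,\eta/2\}$. Hence $E=E_++E_-$ is a projection, and $E\tilde gE$ is invertible on its range.

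The projection $P=1-E$ satisfies $\|P\delta_x\|\leq7\tau$ for all $x\in Z$. Apply Lemma \ref{compress} to the restriction of $P$ to $\ell^2(Z)$. This gives $w_0:\ell^2(Z)\to\ell^2(Q)$ with
\[
\|(w_0\oplus1\oplus1)\zeta\|^2\geq(1-112m^3\tau)\|\zeta\|^2=\tfrac12\|\zeta\|^2
\]
for $\zeta$ in the range of $P$. The polar decomposition of $(w_0\oplus1\oplus1)P$ yields a partial isometry $\theta$ in the algebra, with $\theta^*\theta=P$ and $\theta\theta^*\leq1_{3Q}$. Then
\[
\begin{pmatrix}\tilde g&\theta^*\\\theta&1-\theta\theta^*\end{pmatrix}\cong\begin{pmatrix}E\tilde gE&E\tilde gP&0\\P\tilde gE&P\tilde gP&P\\0&P&0\end{pmatrix}\oplus1.
\]
Eliminating the lower right $2\times2$ block of the $3\times3$ matrix leaves $E\tilde gE$. So this operator is invertible, and it borders $g$ by $2Q\sqcup3Q$.
\end{proof}

\begin{prop}\label{seven}
Let $Q\subseteq X$ be non-empty, and assume that $K_0(A)\to K_0(A/I_Q)$ is surjective. Let $b\in A$ be self-adjoint and invertible modulo $I_Q$. Then there are arbitrarily small real diagonal operators $V$ such that $b+V$ can be bordered by $7Q$.
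\end{prop}

\begin{proof}
\emph{Step 1: a perturbation.} Invertibility modulo $I_Q$ gives $N=N_s(Q)$ and $a,a'\in A$ with $\|1-ab-a'1_N\|<1/2$. So there is $c>0$ with $\|b\xi\|+\|1_N\xi\|\geq c\|\xi\|$ for all $\xi$. Take $\epsilon,\eta\leq c/4$, let $V$ be as in Lemma \ref{wegner}, and put $h=b+V$. On the range of $P=\chi_{[-\eta,\eta]}(h)$ we have $\|1_N\xi\|\geq\frac c2\|\xi\|$.

Apply Lemma \ref{compress} to the restriction of $P$ to $\ell^2(N)$. If $\eta$ is small enough, we get a finite propagation operator $w:\ell^2(X)\to\ell^2(Q)$, vanishing on $\ell^2(X\setminus N)$, that is bounded below on the range of $P$. By \eqref{below}, $h^2+w^*w$ is invertible. In particular $h$ is invertible modulo $I_Q$.

\emph{Step 2: some border.} Let $p\in A/I_Q$ be the positive spectral projection of the image of $h$. Its class lifts to $K_0(A)$, so some $p\oplus1_k\oplus0_l$ lifts to a projection $\tilde p\in M_n(A)$. Put $\tilde h=h\oplus1_k\oplus(-1_l)$, and let $\rho\in M_n(A)$ be a positive invertible element that agrees with $|\tilde h|^{1/2}$ modulo $M_n(I_Q)$. Then $\rho(2\tilde p-1)\rho$ is invertible and agrees with $\tilde h$ modulo $M_n(I_Q)$.

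Approximating the difference, we find $Z_0=nN_t(Q)$ and a self-adjoint $e_0\in C^*_u(Z_0)$ with $\tilde h-e_0$ invertible. This is the Schur complement of the lower right $2\times2$ block in
\[
\begin{pmatrix}\tilde h&1_{Z_0}&0\\1_{Z_0}&0&1\\0&1&-e_0\end{pmatrix}.
\]
So $\tilde h$, and hence $h$, can be bordered by $Z=Z_0\sqcup Z_0$. Note that $Z$ contains a coarsely dense copy of $Q$.

\emph{Step 3: shrinking the border.} Let $\left(\begin{smallmatrix}h&\beta\\\beta^*&g\end{smallmatrix}\right)$ be such a bordering. By Step 1 we can write $\beta=hx+w^*y$. A congruence by $\left(\begin{smallmatrix}1&-x\\0&1\end{smallmatrix}\right)$ changes $g$ and replaces $\beta$ by $w^*y$. By Lemma \ref{five}, we may perturb $g$, keeping the matrix invertible, so that $g$ has a bordering $D=\left(\begin{smallmatrix}g&\gamma\\\gamma^*&e\end{smallmatrix}\right)$ by $5Q$. On $X\sqcup Q\sqcup Q\sqcup Z\sqcup5Q\sqcup5Q$, consider
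\[
\begin{pmatrix}
h&w^*&0&0&0&0\\
w&0&-1&0&0&0\\
0&-1&0&y&0&0\\
0&0&y^*&g&\gamma&0\\
0&0&0&\gamma^*&e&1\\
0&0&0&0&1&0
\end{pmatrix}.
\]
Eliminating the blocks in positions $2,3$ and $5,6$ leaves $\left(\begin{smallmatrix}h&w^*y\\y^*w&g\end{smallmatrix}\right)$, so this matrix is invertible. Eliminating instead the block $D$ in positions $4,5$ does not alter $h$, and leaves a bordering of $h$ by $Q\sqcup Q\sqcup5Q$.
\end{proof}

Property A is used only in the next lemma. We use it in the following form \cite[Theorem 1.2.4]{Wil}: for all $r,\delta>0$ there are functions $\phi_i:X\to[0,1]$ with uniformly bounded supports such that $\sum_i\phi_i^2=1$, and $\sum_i|\phi_i(x)-\phi_i(y)|^2\leq\delta$ whenever $d(x,y)\leq r$.

\begin{lem}\label{local}
Let $X$ have property A, let $h\in\C_u[X]$ be self-adjoint, and let $\epsilon>0$. There is $R$ with the following property. Let $Y$ be the set of $x$ such that $B(x,R)$ supports a unit vector $\xi$ with $\|h\xi\|\leq\epsilon$. Then $\|h\xi\|\geq\frac\epsilon2\|\xi\|$ for all $\xi\in\ell^2(X\setminus Y)$.
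\end{lem}

\begin{proof}
The $(x,y)$ entry of $h^2-\sum_i\phi_ih^2\phi_i$ is $\frac12(h^2)_{xy}\sum_i|\phi_i(x)-\phi_i(y)|^2$. By bounded geometry we can choose the $\phi_i$ so that this operator has norm at most $\epsilon^2/2$. Let $R$ bound the diameters of their supports. If $\xi\in\ell^2(X\setminus Y)$, then each non-zero $\phi_i\xi$ is supported in an $R$-ball centred outside $Y$. Hence
\[
\|h\xi\|^2\geq\sum_i\|h\phi_i\xi\|^2-\tfrac{\epsilon^2}2\|\xi\|^2\geq\tfrac{\epsilon^2}2\|\xi\|^2.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{rr thm}(2)]
If $A$ has real rank zero, then projections in matrix algebras over its quotients lift \cite[Theorems 2.10 and 3.14]{BP}. So each map $K_0(A)\to K_0(A/I_Y)$ is surjective. This is the obstruction used in \cite{LW} for $\Z^2$.

Conversely, assume that all these maps are surjective. Let $h$ be a self-adjoint contraction of propagation at most $r$, and let $0<\epsilon<1$. We will find an invertible self-adjoint element within $7\epsilon$ of $h$.

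Apply Lemma \ref{local} to $(h,\epsilon)$, and call the results $R$ and $Y_0$. If $\xi$ is a unit vector with $\|h\xi\|\leq\epsilon/4$, then $t=\|1_{Y_0}\xi\|$ satisfies $\frac\epsilon2(1-t)\leq\frac\epsilon4+t$, so $t\geq\epsilon/6$. Let $k=h+V$ be given by Lemma \ref{wegner} for the parameters $\epsilon/8$ and $\eta\leq\epsilon/8$. Then the support of any unit vector $\xi$ with $\|k\xi\|\leq\eta$ contains at least $\epsilon^3/(576\eta)$ points of $Y_0$. We choose $\eta$ so small that among these there must be seven which are pairwise more than $2(R+r)$ apart.

Now apply Lemma \ref{local} to $(k,\eta)$, and call the results $R'$ and $Y$. Then $k$ is invertible modulo $I_Y$, and we are done if $Y$ is empty. Otherwise, let $Q$ be a maximal subset of $Y$ whose points are more than $2(R+R'+r)$ apart, so that $I_Q=I_Y$. For each $y\in Q$, choose seven points $x_{y,j}\in Y_0\cap B(y,R')$ as above, and unit vectors $\xi_{y,j}$ supported in $B(x_{y,j},R)$ with $\|h\xi_{y,j}\|\leq\epsilon$.

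Let $q\in I_Q$ be the projection onto the closed span of the $\xi_{y,j}$. The balls $B(x_{y,j},R+r)$ are disjoint, so $\|kq\|\leq2\epsilon$. Hence $k'=(1-q)k(1-q)$ is within $4\epsilon$ of $k$, and $k'+q$ is invertible modulo $I_Q$. After conjugating by a finite propagation unitary that takes each $\xi_{y,j}$ to $\delta_{x_{y,j}}$, we may assume that $q=1_{Q'}$, where $Q'=\{x_{y,j}\}$.

Proposition \ref{seven} gives a real diagonal $V'$ with $\|V'\|\leq\epsilon$ such that $k'+q+V'$ can be bordered by $7Q$. Its direct summand on $Q'$ is invertible. So its direct summand $k'+(1-q)V'$ on $X\setminus Q'$ can also be bordered by $7Q$. The bijection $(y,j)\mapsto x_{y,j}$ moves points a bounded distance, so we may use $Q'$ as the border. Thus $k'+(1-q)V'$ is a limit of invertible self-adjoint elements of $A$, which completes the proof.
\end{proof}

\section{Real rank zero and uniformly finite homology}\label{hom sec}

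In this section we convert the $K$-theoretic criterion into the geometric one of Theorem \ref{rr thm}(3).

An \emph{$n$-chain} on $X$ is a bounded function $c:X^{n+1}\to\Z$ that vanishes on all tuples of sufficiently large diameter. With the usual boundary $\partial$, these chains have homology $H_*(X)$. The \emph{support} of $c$ is the set of points occurring in tuples where $c\neq0$. We say that $c$ has \emph{size at most $r$} if these tuples have diameter at most $r$ and $|c|\leq r$. By coning, a cycle of positive degree and size at most $r$, whose support has diameter at most $D$, bounds a chain of size at most $\max\{r,D\}$ in that support. Also, $H_*(Y)\to H_*(N_s(Y))$ is an isomorphism for every $s$, by coarse invariance \cite{BW}.

The link with $K$-theory is the following version, for ideals, of the argument behind \cite[Corollary H]{BDGW}.

\begin{prop}\label{hk}
Suppose that $\asdim X<\infty$, and that $H_n(Y)=0$ for all $n\geq3$ and all $Y\subseteq X$. Then there are isomorphisms $H_1(Y)\cong K_1(I_Y)$, compatible with inclusions of subsets of $X$.
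\end{prop}

\begin{proof}
Let $G$ be a second countable, Hausdorff, ample, principal and amenable groupoid, and let $B$ be a separable $G$-$C^*$-algebra. Proietti and Yamashita \cite[Theorem A]{PY}, using Tu's theorem \cite{Tu}, construct a convergent spectral sequence
\[
E^2_{pq}=H_p(G,K_q(B))\Rightarrow K_{p+q}(G\ltimes B),
\]
concentrated in $p\geq0$. It comes from a functorial resolution of $B$, and is natural in $B$. By taking direct limits it extends to directed unions of separable $G$-algebras.

The coarse groupoid of $X$ can be written as $\beta X\rtimes G$ with $G$ second countable and ample \cite[Lemma 3.3]{STY}. Here $G^{(0)}$ is the spectrum of a subalgebra of $\ell^\infty(X)$ generated by countably many projections, and invariant under countably many partial translations that generate the coarse structure. We are free to adjoin countably many further projections and their translates. For each integer $r$, adjoin a finite partition of $X$ into sets whose points are more than $r$ apart. This makes $G$ principal and Hausdorff. Adjoin also the unions of the colours of a cover witnessing $\asdim X<\infty$ at scale $r$. This gives $G$ finite dynamic asymptotic dimension, so that it is amenable \cite[Corollary 8.25]{GWY}.

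Let $B_Y$ be the closure of $\bigcup_s\ell^\infty(N_s(Y))$. This is a directed union of separable $G$-algebras, and $G\ltimes B_Y=I_Y$. We have $K_1(B_Y)=0$, and $K_0(B_Y)$ is the group of bounded integer functions supported in some $N_s(Y)$. The bar complex for $H_*(G,K_0(B_Y))$ is the complex of chains supported in some $N_s(Y)$; compare \cite[Theorem G]{BDGW}. Its homology is $H_*(Y)$.

Thus $E^2_{pq}$ is $H_p(Y)$ for $q$ even, and zero for $q$ odd. It vanishes for $p\geq3$, so all differentials are zero. The only contribution to $K_1(I_Y)$ is $E^2_{1,0}=H_1(Y)$.
\end{proof}

The next lemma supplies the vanishing hypothesis. Its proof cuts cycles along walls of lower dimension, an idea that goes back to Dranishnikov's asymptotic inductive dimension \cite{Dr1}.

\begin{lem}\label{vanish}
Let $\asdim X\leq d<\infty$ and $n\geq1$. Suppose that $H_n(W)\to H_n(X)$ is injective for every $W\subseteq X$ with $\asdim W<d$. Then $H_{n+1}(Y)=0$ for every $Y\subseteq X$.
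\end{lem}

\begin{proof}
The hypotheses pass to subspaces, so we may take $Y=X$. If $d=0$, then every cycle splits into cycles on disjoint uniformly bounded sets, and these can be coned. So assume $d\geq1$.

\emph{Step 1: cutting.} Call $U\subseteq X$ \emph{good} if each wall $\partial_sU=N_s(U)\cap N_s(X\setminus U)$ has asymptotic dimension less than $d$. Let $U$ be good, and let $c$ be an $(n+1)$-cycle of size at most $s$ supported in $Z$. Let $c_U$ be the restriction of $c$ to tuples whose first entry is in $U$. Then $\partial c_U$ is supported in $W=Z\cap\partial_sU$, so by hypothesis it equals $\partial e$ for a chain $e$ on $W$. Hence
\[
c=(c_U-e)+(c-c_U+e)
\]
is a sum of cycles supported in $Z\cap N_s(U)$ and $Z\cap N_s(X\setminus U)$ respectively.

\emph{Step 2: good sets.} Put $\Delta_0=0$. Recursively, let $\rho_j=j+\Delta_{j-1}$, and choose a $(d+1)$-colour cover of $X$ at scale $2\rho_j$ by sets of diameter at most $D_j$. Let $\mathcal B_j$ be its first colour, and put $\Delta_j=\Delta_{j-1}+D_j+2\rho_j$.

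For $U\subseteq X$ define $U^{(0)}=U$ and $U^{(k)}=(U')^{(k-1)}$, where $U'$ is the union of $U$ with all the sets $N_{\rho_k}(B)$, $B\in\mathcal B_k$, that meet $U$. The sets $N_{\rho_k}(B)$ are disjoint, so each is contained in $U'$ or misses it. By induction, $U\subseteq U^{(k)}\subseteq N_{\Delta_k}(U)$, and for $j\leq k$ and $B\in\mathcal B_j$ the set $N_j(B)$ is contained in $U^{(k)}$ or misses it. So $\partial_sU^{(k)}$ misses $\bigcup\mathcal B_j$ whenever $s\leq j\leq k$.

Now let $U_1,U_2,\dots$ be finite sets, and put $U=\bigcup_kU_k^{(k)}$. We have $\partial_sU\subseteq\bigcup_k\partial_sU_k^{(k)}$. So for every $j\geq s$, all but finitely many points of $\partial_sU$ are covered by the other $d$ colours of the $j$th cover. Therefore $U$ is good.

\emph{Step 3: reduction to finite cycles.} Take the $U_k$ to be concentric annuli whose widths and mutual distances grow sufficiently fast. Cutting along $U$ writes any cycle as a sum of two cycles, each of whose supports misses arbitrarily wide annuli. It therefore suffices to show that $c=\sum_kc_k$ is a boundary, where the $c_k$ are cycles of uniformly bounded size on disjoint finite sets $Z_k$, and $d(Z_k,\bigcup_{l\neq k}Z_l)\to\infty$. Let $m_k$ be the least size of a chain on $Z_k$ with boundary $c_k$. We are done if the $m_k$ are bounded, so suppose that they are not.

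\emph{Step 4: a contradiction.} For each $k$, choose a cover of $X$ with colours $\mathcal C_k^0,\dots,\mathcal C_k^d$ at scale $2\Delta_k+5k$, by sets of diameter at most $D_k'$. Put $M_k=D_k'+2\Delta_k+4k$. Pass to a subsequence of the $c_k$ and relabel, so that $m_k>(d+1)M_k$ and the sets $N_{\Delta_k+2k}(Z_k)$ are disjoint. By Step 2, the sets
\[
U^i=\bigcup_k\Big(N_k\big(Z_k\cap\textstyle\bigcup\mathcal C_k^i\big)\Big)^{(k)},\qquad 0\leq i\leq d,
\]
are good. Cutting successively along them gives $c=c^0+\dots+c^d+c^{d+1}$. For some $s$, all the summands are cycles on $\bigcup Z_k$ of size at most $s$, the cycle $c^i$ is supported in $N_s(U^i)$ for $i\leq d$, and $c^{d+1}$ is supported in $\bigcap_iN_s(X\setminus U^i)$.

Let $k>s$. Each point of $Z_k$ has its $k$-ball inside some $U^i$, so $c^{d+1}$ vanishes on $Z_k$. For $i\leq d$, the part of $c^i$ on $Z_k$ is supported in the sets $N_{\Delta_k+2k}(C)$, $C\in\mathcal C_k^i$. These are more than $k$ apart and have diameter at most $M_k$. Coning on each of them gives $m_k\leq(d+1)M_k$, a contradiction.
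\end{proof}

Applying the lemma successively for $n=1,2,\dots$ gives the following.

\begin{cor}\label{vancor}
Suppose that $\asdim X<\infty$ and that $H_1(Y)\to H_1(X)$ is injective for all $Y\subseteq X$. Then $H_n(Y)=0$ for all $n\geq2$ and all $Y\subseteq X$. \qed
\end{cor}

\begin{proof}[Proof of Theorem \ref{rr thm}(3)]
Spaces of finite asymptotic dimension have property A; see \cite{Wil}. If the maps on $H_1$ are injective, then Corollary \ref{vancor} and Proposition \ref{hk} show that the maps on $K_1$ are injective. So the real rank is zero by Theorem \ref{rr thm}(2).

For the converse we use induction on $d=\asdim X$. Suppose $\rr C^*_u(X)=0$. Real rank zero passes to corners \cite{BP}, so the inductive hypothesis and Corollary \ref{vancor} give $H_n(W)=0$ whenever $n\geq2$ and $W\subseteq X$ has $\asdim W<d$. By Lemma \ref{vanish}, $H_n(Y)=0$ for all $n\geq3$ and $Y\subseteq X$; this also covers the case $d=0$. Proposition \ref{hk} now identifies the maps on $H_1$ with those on $K_1$, which are injective by Theorem \ref{rr thm}(2).
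\end{proof}

\section{A two-dimensional example with real rank zero}\label{ex sec}

In this section we prove Theorem \ref{conj thm}(1). The example is a large-scale version of Pontryagin's surface \cite{Pon}, which has covering dimension two but carries no integral $2$-cycles. Dranishnikov \cite{Dr2} used constructions of this kind to separate other notions of asymptotic dimension.

Divide a triangle $\Delta$ into sixteen congruent triangles by lines parallel to its sides. Exactly one of these has no vertex on $\partial\Delta$. Replace that one by the six-vertex triangulation of $\R P^2$ with an open triangle removed. The result is a M\"obius band $M$ with $24$ triangles, whose boundary is $\partial\Delta$ with each side cut into four edges. Sending the three new vertices to a vertex of the replaced triangle defines a simplicial map from $M$ to the subdivided $\Delta$, which is the identity on the boundary.

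Put $S_0=\Delta$, and obtain $S_{n+1}$ from $S_n$ by replacing every triangle with a copy of $M$. Each $S_n$ is a triangulated surface with one boundary circle, and its vertices have degree at most nine. The maps $M\to\Delta$ combine to maps $\phi:S_{n+1}\to S_n$. These are affine on each simplex, and contract $\ell^1$-distances in barycentric coordinates there by a factor of at least four.

Let $X_n$ be the vertex set of $S_n$ with the edge-path metric. Then
\begin{equation}\label{contract}
\|\phi^k(x)-\phi^k(y)\|_1\leq2\cdot4^{-k}d(x,y)\qquad(x,y\in X_n,\ k\leq n).
\end{equation}
Let $X=\bigsqcup X_n$, with any metric that extends these metrics and satisfies $d(X_n,X_m)\geq n+m$ for $n\neq m$. This has bounded geometry.

\begin{lem}\label{coarsen}
For each $r$ there are a two-dimensional simplicial complex $K$ with vertices in $X$, and a map $f:X\to K^{(0)}$, such that
\begin{enumerate}
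\item $f$ moves points a bounded distance, and takes sets of diameter at most $r$ to simplices;
\item every triangle of $K$ lies in a copy of $M$ in $K$ whose interior edges meet no other triangles, and these copies have uniformly bounded diameter in $X$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $k$ with $6r<4^k$, and let $n>\max\{k,r\}$. The complex $S_n$ arises from $S_{n-k}$ by replacing each triangle with a connected complex of $24^k$ triangles. In particular, the vertices of $S_{n-k}$ are points of $X_n$. For $x\in X_n$, let $f(x)$ be a vertex of $S_{n-k}$ at which $\phi^k(x)$ has barycentric coordinate at least $1/3$. Then $d(x,f(x))\leq24^k$. If $d(x,y)\leq r$, then \eqref{contract} shows that $f(y)$ is a vertex of the smallest simplex containing $\phi^k(x)$.

Let $f$ send the finitely many remaining $X_n$ to a single one of their points. Take $K$ to be the disjoint union of this point and the complexes $S_{n-k}$. Part (2) holds because $n-k\geq1$.
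\end{proof}

\begin{proof}[Proof of Theorem \ref{conj thm}(1)]
The fibres of $f$ form a uniformly bounded cover such that each set of diameter at most $r$ meets at most three members. By a standard reformulation of asymptotic dimension \cite{BD}, $\asdim X\leq2$.

Suppose that $\asdim X\leq1$. A two-colour cover at scale $1$ gives a partition of $X$ into blocks of diameter at most some $D$, such that each triangle of each $S_n$ meets at most two blocks. Take $n$ with $6D<4^n$. By \eqref{contract}, we can label each block of $X_n$ by a vertex of $\Delta$ at which the barycentric coordinate of $\phi^n$ is positive throughout the block. This labelling satisfies Sperner's condition on $\partial S_n$. The parity proof of Sperner's lemma applies to any triangulated surface with one boundary circle, and gives a triangle with three different labels. This is a contradiction, so $\asdim X=2$.

It remains to check the criterion of Theorem \ref{rr thm}(3). Let $c$ be a $2$-chain of size at most $r$ whose boundary $z$ is supported in $Y$. It suffices to show that $z$ bounds a chain in some $N_s(Y)$.

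Take $K$ and $f$ from Lemma \ref{coarsen}. Order the vertices of $K$, and let $\alpha$ be the usual chain map from ordered to oriented simplicial chains. It sorts a tuple, with the sign of the permutation, and kills tuples with a repeated entry. Both $f_*$ and $\alpha$ are chain homotopic to the identity by homotopies with bounded coefficients that move supports a bounded distance. So $z$ is homologous to $\partial(\alpha f_*c)$ in a bounded neighbourhood of $Y$.

Now $\alpha f_*c$ is an integral simplicial $2$-chain on $K$. If a copy of $M$ as in the lemma is sufficiently far from $Y$, then the boundary of this chain vanishes on its interior edges. Since $M$ is connected and non-orientable, the chain vanishes on that copy. Hence $\alpha f_*c$ is supported in a bounded neighbourhood of $Y$, as required.
\end{proof}

\begin{rem}
If $\asdim X\leq1$, then Lemma \ref{coarsen}(1) holds with $K$ a graph, namely the nerve of a suitable cover. The last argument then gives $\alpha f_*c=0$. So Theorem \ref{rr thm}(3) also recovers the result of An and Liu \cite{AL} on uniform Roe algebras.
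\end{rem}

\section{Higher dimensions}\label{high sec}

In this section we prove Theorem \ref{conj thm}(2). Throughout, assume that $\asdim X=d<\infty$ and $\rr C^*_u(X)=0$; we must show that $d\leq3$. By Theorem \ref{rr thm}(3) and Corollary \ref{vancor}, all inclusions of subspaces of $X$ are injective on $H_n$ for $n\geq1$, and $H_n$ vanishes on all subspaces for $n\geq2$. We will turn this into a statement about cocycles, and then use obstruction theory to lower the dimension of a nerve. The role of bounded cochains here follows Dranishnikov \cite{Dr2}.

\begin{lem}\label{uniform}
For $n\geq2$ and $r>0$ there is $R$ with the following property. For every finitely supported $n$-chain $c$ of size at most $r$, there is a finitely supported chain $b$ of size at most $R$ such that $c-\partial b$ is supported in $N_R(\supp\partial c)$.
\end{lem}

\begin{proof}
We first claim that some $R$ works for all $c$ supported outside some finite set $F$. Otherwise there are chains $c_k$ for which $R=k$ fails, with $d(\supp c_k,\supp c_l)>k+l$ for $k\neq l$. Put $c=\sum c_k$ and $Z=\supp c$. Injectivity on $H_{n-1}$ gives a chain $e$ on $\supp\partial c$ with $\partial e=\partial c$. As $H_n(Z)=0$, we have $c-e=\partial b$ for a chain $b$ on $Z$. For large $k$, the part of $b$ on $\supp c_k$ contradicts the choice of $c_k$.

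For general $c$, apply the claim to the part of $c$ on tuples avoiding $F$. This gives $b$ such that $e=c-\partial b$ is supported in $N_{R+r}(F\cup\supp\partial c)$ and has size at most some $r'$ independent of $c$. If $F$ is within $2(R+r)+r'$ of $\supp\partial c$, it suffices to enlarge $R$. Otherwise the part of $e$ in $N_{R+r}(F)$ is a cycle, which we remove by coning.
\end{proof}

An \emph{$n$-cochain} is a function on $X^{n+1}$, and $\partial^*$ denotes the coboundary. An \emph{$r$-tuple} is a tuple of diameter at most $r$.

\begin{lem}\label{cocycle}
For $n\geq3$ and $r>0$ there is $R\geq r$ with the following property. Let $\omega$ be an integral $n$-cochain supported in a finite set $S$, with $\partial^*\omega=0$ on $R$-tuples. Then there is an integral cochain $\gamma$ supported in $N_R(S)$ with $\partial^*\gamma=\omega$ on $r$-tuples.
\end{lem}

\begin{proof}
Let $\Gamma$ be the group of finitely supported $\R/\Z$-valued $n$-chains on $r$-tuples whose boundaries vanish on all tuples in $N_R(S)$. Characters separate the points of an abelian group, so it suffices to show that $\langle\omega,c\rangle=0$ for all $c\in\Gamma$.

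Lift $c$ to a real chain $\tilde c$ with values in $[0,1)$. The restriction $z$ of $\partial\tilde c$ to tuples in $N_R(S)$ is an integral $(n-1)$-chain, whose size is bounded in terms of $r$. Both $\partial z$ and $\partial\tilde c-z$ are supported outside $N_{R-r}(S)$. Apply Lemma \ref{uniform} to $z$ to get $b$, and put $\hat c=\tilde c-b$. There is a constant $R_1$, independent of $R$, $S$ and $c$, such that $\hat c$ is a finitely supported real lift of $c$ of size at most $R_1$, with boundary supported outside $N_{R-R_1}(S)$.

For $c_1,c_2\in\Gamma$, the chain $e=\hat c_1+\hat c_2-\widehat{c_1+c_2}$ is integral and has size at most $3R_1$. Its boundary is supported outside $N_{R-R_1}(S)$. If $R$ is large enough in terms of $R_1$, Lemma \ref{uniform} writes $e$ as the boundary of a chain on $R$-tuples plus a chain supported outside $S$. Hence $\langle\omega,e\rangle=0$.

Thus $c\mapsto\langle\omega,\hat c\rangle$ is a homomorphism from $\Gamma$ to $\R$. It is bounded by $R_1\|\omega\|_1$, so it is zero. Reducing modulo $\Z$ gives the result.
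\end{proof}

We recall some standard facts about nerves \cite{BD}. For each $\lambda$ there is a uniformly bounded cover of $X$ of multiplicity at most $d+1$ such that every $\lambda$-ball lies in a member. Its nerve $L$ has dimension at most $d$ and bounded degree; we call it a \emph{$\lambda$-nerve}. A partition of unity gives a map $X\to L$ that is $(C_d/\lambda)$-Lipschitz for the $\ell^1$-metric. Choosing for each $x$ a member containing $B(x,\lambda)$ gives a map $p:X\to L^{(0)}$ that takes $\lambda$-tuples to simplices. Choosing a point in each member gives a map $q:L^{(0)}\to X$, which we use to measure distances between simplices of different nerves.

Conversely, suppose that for every $\epsilon>0$ there is an $\epsilon$-Lipschitz map from $X$ to a complex of dimension at most $d-1$, with uniformly bounded preimages of simplices. Then $\asdim X\leq d-1$.

\begin{proof}[Proof of Theorem \ref{conj thm}(2)]
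Suppose that $d\geq4$. Fix $\lambda$ and a $\lambda$-nerve $L_1$. We will map $L_1$ to a $(d-1)$-dimensional complex, with a Lipschitz constant that depends only on $d$. All vertex sets are given total orders, and $\rho^*$ denotes the simplicial cochain dual to a simplex $\rho$.

\emph{Step 1: local primitives.} Choose successively coarser nerves $L_2$ and $L_3$, so that $\phi=p_2q_1:L_1\to L_2$ and $\psi=p_3q_2:L_2\to L_3$ are simplicial. By Lemma \ref{cocycle}, we may arrange that both maps pull back every finitely supported integral cocycle of degree $d-1$ or $d$ to the coboundary of an integral cochain supported within a fixed distance of it. This is where we use $d-1\geq3$.

For each $d$-simplex $\rho$ of $L_3$, choose such a primitive $t\rho^*$ of $\psi^*\rho^*$. For each $(d-1)$-simplex $\rho$ of $L_3$, the cochain $\psi^*\rho^*-t\partial^*\rho^*$ is then a cocycle; choose such a primitive $t'\rho^*$ of its pullback under $\phi$. By bounded geometry, only finitely many systems of linear equations occur up to relabelling, so the primitives can be chosen with uniformly bounded coefficients. Extending linearly gives maps on real cochains with
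\begin{equation}\label{homotopy}
\partial^*t=\psi^*\ \text{ in degree }d,\qquad\partial^*t'=\phi^*\psi^*-\phi^*t\partial^*\ \text{ in degree }d-1.
\end{equation}
They preserve integrality, are bounded for the supremum norm, and move supports a bounded distance.

\emph{Step 2: bounded primitives.} Let $K$ be a $\Lambda$-nerve, with $\Lambda$ to be chosen, and let $f:X\to K$ be the partition of unity map. Write $K_j$ for the $j$th barycentric subdivision. In the interior of each $d$-simplex $\sigma$ of $K$, fix a closed $d$-simplex $\sigma_0$ of $K_2$. Choose $j\geq3$, depending only on $d$ and $\|t\|$, so that $\sigma_0$ is divided into $N\geq\|t\|$ simplices $\sigma_1,\dots,\sigma_N$ in $K_j$, which we orient like $\sigma_0$. Let $\theta:K_j\to K_2$ be the iterated last-vertex map. Exactly one of these simplices, say $\sigma_1$, maps onto $\sigma_0$, so $\theta^*\sigma_0^*=\sigma_1^*$.

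For a vertex $v$ of $L_3$, let $f_j(v)$ be a vertex of $K_j$ at which $f(q_3v)$ has maximal barycentric coordinate. If $\Lambda$ is large, then $f_j:L_3\to K_j$ is simplicial. Put $F_0=\theta f_j\psi\phi:L_1\to K_2$.

Joining $\sigma_1$ to $\sigma_i$ by a simple chain of adjacent $d$-simplices in $\sigma_0$ writes $\sigma_1^*-\sigma_i^*$ as the coboundary of a cochain with values in $\{0,\pm1\}$. Average over $i$ and pull back to $L_3$. For $\omega=f_j^*\sigma_1^*$, this gives
\[
\omega=\partial^*\beta+\mu,\qquad\|\beta\|_\infty\leq1,\quad\|\mu\|_\infty\leq1/N.
\]
Define an integral $(d-1)$-cochain on $L_1$ by $\gamma_\sigma=\phi^*t\omega+\partial^*\lfloor t'\beta\rfloor$. By \eqref{homotopy}, $\partial^*\gamma_\sigma=F_0^*\sigma_0^*$ and
\[
\gamma_\sigma=\phi^*\psi^*\beta+\phi^*t\mu-\partial^*\big(t'\beta-\lfloor t'\beta\rfloor\big).
\]
Hence $\|\gamma_\sigma\|_\infty\leq d+2$, a bound that does not involve $\lambda$.

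The cochain $\gamma_\sigma$ is supported within a distance independent of $\Lambda$ from the $f$-preimage of the star of $\sigma_0$ in $K_j$. That star lies at a fixed positive distance from $\partial\sigma$. So for large $\Lambda$, if $\gamma_\sigma$ is non-zero on a face of a simplex $\rho$ of $L_1$, then $fq_3\psi\phi$ takes the vertices of $\rho$ into the interior of $\sigma$. In particular $F_0(\rho)\subseteq\sigma$, and $\sigma$ is determined by $\rho$.

\emph{Step 3: obstruction theory.} Let $K^\circ$ be $K$ with the interiors of all the $\sigma_0$ removed. The map $F_0$ takes the $(d-1)$-skeleton of $L_1$ into $K^\circ$. Change it on each $(d-1)$-simplex $\rho$ with $\gamma_\sigma(\rho)\neq0$, relative to $\partial\rho$, by the element
\[
-\gamma_\sigma(\rho)\in\Z\cong\pi_{d-1}(\sigma\setminus\mathrm{int}\,\sigma_0).
\]
Since $\partial^*\gamma_\sigma=F_0^*\sigma_0^*$, the new map has degree zero on the boundary of every affected $d$-simplex. So it extends over that simplex within $\sigma\setminus\mathrm{int}\,\sigma_0$. On the unaffected $d$-simplices we keep $F_0$, which already takes them into $K^\circ$.

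Each modification and extension is determined by a simplicial map from a simplex to the second subdivision of a $d$-simplex, together with integers bounded by $d+2$. There are finitely many such data, so we can use Lipschitz models from a finite list that depends only on $d$. Compose with the radial retraction from $K^\circ$ onto the $(d-1)$-skeleton of $K$. We obtain a map $F:L_1\to K^{(d-1)}$ whose Lipschitz constant depends only on $d$.

For each simplex $\rho$, the sets $F(\rho)$ and $F_0(\rho)$ lie in a common simplex of $K$. So the composite $X\to L_1\to K^{(d-1)}$ has uniformly bounded preimages of simplices. Its Lipschitz constant is at most $C'_d/\lambda$. As $\lambda$ was arbitrary, $\asdim X\leq d-1$, a contradiction.

Thus $\rr C^*_u(X)\neq0$ when $4\leq\asdim X<\infty$, and Theorem \ref{rr thm}(1) finishes the proof.
\end{proof}

For $d=3$ this argument would need Lemma \ref{cocycle} in degree two. That does not follow from real rank zero: it fails for the space of Section \ref{ex sec}, as one sees by pairing with the mod $2$ fundamental classes of the surfaces $S_n$. We are left with the following question.

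\begin{question}
Is there a space of asymptotic dimension three, or of infinite asymptotic dimension, whose uniform Roe algebra has real rank zero? Is there a group of asymptotic dimension two with this property?
\end{question}

\end{document}
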